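\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RS}{\widehat{\mathbb{C}}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\co}{\overline{\operatorname{co}}\,}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Crit}{Crit}

\title[Critical orbits and equilibrium states]{Critical orbits, zero Lyapunov exponents and equilibrium states for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every rational map of the Riemann sphere of degree at least two, each ergodic measure on the Julia set with zero Lyapunov exponent is a limit of empirical measures of a single critical point. It follows that a H\"older potential is hyperbolic if and only if its pressure exceeds its upper Birkhoff average along each of finitely many critical orbits. This extends to all rational maps the pressure gap criterion for uniqueness of equilibrium states that Huneycutt and Thompson found for parabolic maps. We also obtain statistical versions of theorems of Fatou and Ma\~n\'e. For example, given a Cremer cycle, some critical orbit spends a set of times of upper density one in every neighborhood of it. The proof rests on a submodularity property of the hyperbolic metric. It needs no hypothesis on critical recurrence, renormalization or shrinking of pull-backs.
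\end{abstract}
\maketitle

\section{Introduction}

We study equilibrium states for an arbitrary rational map, and we locate the obstruction to their uniqueness in the orbits of the critical points. Throughout, $f:\RS\to\RS$ is a rational map of degree $d\ge2$. We denote its Julia set by $J$, its set of critical points by $\Crit$, and its finite set of parabolic periodic points by $\Omega$. For a continuous potential $\varphi:J\to\bbR$, we write $S_n\varphi=\sum_{k=0}^{n-1}\varphi\circ f^k$, and $P(\varphi)$ is the topological pressure of $\varphi$ for $f|_J$.

The potential $\varphi$ is \emph{hyperbolic} if, for some $n\geq1$,
\begin{equation}\label{hyp}
\sup_J\frac1nS_n\varphi<P(\varphi).
\end{equation}
By work of Denker, Przytycki and Urba\'nski \cite{DU,P90,DPU}, completed by Inoquio-Renteria and Rivera-Letelier \cite{IR}, a hyperbolic H\"older potential has a unique equilibrium state. Condition \eqref{hyp} involves every orbit in $J$, and one would like to know which orbits matter. The main theorem of \cite{IR} reduces this to the question of which invariant measures have zero Lyapunov exponent.

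Huneycutt and Thompson \cite{HT} treated parabolic maps, that is, maps with $\Omega\neq\emptyset$ and no critical point in $J$. Let $A(\Omega,\varphi)$ be the largest average of $\varphi$ over a parabolic cycle. They proved that a H\"older potential is then hyperbolic exactly when $A(\Omega,\varphi)<P(\varphi)$, and they singled out the search for criteria of this kind as a direction for the theory.

When $J$ contains critical points, there are many more sources of zero exponents. They include Cremer cycles, boundaries of rotation domains and attractors of infinitely renormalizable maps. One quadratic polynomial can have uncountably many ergodic measures with zero exponent \cite{CR}. We show that finitely many orbits nevertheless account for all of them. Define
\[
A(f,\varphi):=\max\Big\{A(\Omega,\varphi),\ \max_{c\in\Crit\cap J}\ \limsup_{n\to\infty}\frac1nS_n\varphi(c)\Big\},
\]
where a maximum over the empty set is $-\infty$.

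\begin{thm}\label{thm:A}
Let $f$ be a rational map of degree $d\geq2$ and let $\varphi:J\to\bbR$ be H\"older continuous. Then $\varphi$ is hyperbolic if and only if
\[
A(f,\varphi)<P(\varphi).
\]
If this gap holds, then $\varphi$ has a unique equilibrium state, which is fully supported, has positive entropy and is exponentially mixing. If the gap fails, then $\varphi$ has an equilibrium state with zero entropy.
\end{thm}

It is classical that measures with zero exponent are supported on the closure of the critical orbits. This gives no information when a critical orbit is dense in $J$. In contrast, $A(f,\varphi)$ sees only the \emph{initial} segments of the critical orbits, and only through their averages.

Theorem \ref{thm:A} comes from a description of the measures themselves. Let $e_n(x):=\frac1n\sum_{k=0}^{n-1}\delta_{f^kx}$. Let $\Crit_*$ be the set of critical points that lie in $J$ or in a parabolic basin, and let
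\[
\cC:=\{\text{weak$^*$ accumulation points of the sequences }(e_n(c))_{n\ge1},\ c\in\Crit_*\}.
\]
This is a compact set of invariant measures on $J$. We write $\co\cC$ for its closed convex hull, and $\chi(\mu)=\int\log|f'|\,d\mu$ for the Lyapunov exponent. Our key result is the following.

\begin{thm}\label{thm:B}
Let $f$ be a rational map of degree $d\geq2$.
\begin{enumerate}
\item If $\mu$ is an ergodic measure on $J$ with $\chi(\mu)=0$, then $\mu\in\cC$. That is, $e_{n_k}(c)\to\mu$ for some critical point $c$ and some sequence $n_k\to\infty$.
\item If $\mu_k$ are invariant measures on $J$ with $\chi(\mu_k)\to0$, then every accumulation point of $(\mu_k)$ lies in $\co\cC$.
\end{enumerate}
\end{thm}

The examples of \cite{CR} show that the subsequence in (1) is necessary. They also show that a hypothesis is needed in part (2) of the next corollary.

\begin{cor}\label{cor:thermo}
\leavevmode
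\begin{enumerate}
\item If every measure in $\cC$ has positive exponent, then every H\"older potential is hyperbolic.
\item If $e_n(c)$ converges for each $c\in\Crit\cap J$, then at most $2d-2$ ergodic measures on $J$ have zero exponent.
\item Suppose that no measure in $\cC$ is fully supported on $J$. Then a H\"older potential is hyperbolic if and only if it has a unique equilibrium state and this measure is fully supported.
\end{enumerate}
\end{cor}

Part (1) applies, for instance, when $\Omega=\emptyset$ and each critical point in $J$ is generic for a measure of positive entropy. It assumes nothing about derivatives along critical orbits or about how fast these orbits recur. Part (3) was proved for parabolic maps in \cite{HT}.

Fatou showed that Cremer cycles and boundaries of rotation domains lie in the closure of the critical orbits. Ma\~n\'e \cite{Mane} showed that a recurrent critical orbit accumulates on them. Our results say that a critical orbit must also spend most of its time there, along a sequence of time scales. Recall that a compact set $K$ with $f(K)\subset K$ is \emph{expanding} if $|(f^n)'|\geq C\lambda^n$ on $K$ for all $n$, with $C>0$ and $\lambda>1$.

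\begin{cor}\label{cor:fatou}
\leavevmode
\begin{enumerate}
\item If $K\subset J$ is compact, forward invariant and not expanding, then some critical point $c$ satisfies
\[
\liminf_{n\to\infty}\frac1n\sum_{k=0}^{n-1}\dist(f^kc,K)=0 .
\]
\item Let $\mu$ be the invariant measure on a Cremer cycle, or the harmonic measure on one side of a cycle of Siegel disks or Herman rings. Then $\mu$ is an accumulation point of $(e_n(c))$ for some $c\in\Crit\cap J$.
\end{enumerate}
\end{cor}

The harmonic measure in (2) is the limit of the invariant measures on the invariant curves as these approach the chosen side. We also obtain a statistical version of Lyubich's theorem \cite{Lyu} that, when $J\neq\RS$, almost every orbit in $J$ converges to the postcritical set.

\begin{cor}\label{cor:leb}
If $J\neq\RS$, then for Lebesgue almost every $x\in J$ all accumulation points of $(e_n(x))$ lie in $\co\cC$.
\end{cor}

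All of these statements follow from one estimate for finite orbit segments. It says that a segment whose average exceeds the critical averages is uniformly good at a definite proportion of its times. Distances, balls and derivatives are spherical.

\begin{thm}\label{thm:C}
Let $\varphi:\RS\to\bbR$ be continuous and let $a>A(f,\varphi|_J)$. There are an open neighborhood $U$ of $J$, constants $r,\kappa>0$ and an integer $n_0\geq1$ with the following property. Suppose that $n\ge n_0$, that $x,fx,\dots,f^nx\in U$, and that $S_n\varphi(x)>an$. Then there is a set $G\subset\{1,\dots,n\}$ with $\#G\geq\kappa n$ such that:
\begin{enumerate}
\item for each $m\in G$, the map $f^m$ has a holomorphic inverse branch on $B(f^mx,r)$ that sends $f^mx$ to $x$;
\item $|(f^m)'(x)|\geq e^{\kappa n}$ for $m=\max G$.
\end{enumerate}
\end{thm}

The difficulty in the proof is that pull-backs of small disks need not be small. A critical orbit can therefore obstruct an inverse branch while staying far from the orbit along which the branch is taken. We assign a weight to each obstruction, namely the change in a hyperbolic metric caused by adding one puncture. A submodularity inequality for the hyperbolic metric gives two facts about these weights. They decrease with time (Lemma \ref{lem:weights}), and the obstructions that arrive far from the endpoint of the orbit have bounded total weight (Lemma \ref{lem:far}). A counting argument (Proposition \ref{prop:count}) then shows that critical orbits with the wrong statistics contribute a bounded weight on average.

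The closest earlier result we know is due to Hofbauer and Keller \cite{HK}. They showed, for $S$-unimodal interval maps without an absolutely continuous invariant probability, that the statistical limits of typical orbits lie in the closed convex hull of those of the critical orbit. Their tool is the Markov extension, which Bruin and Todd \cite{BT} developed for a class of polynomials with locally connected Julia sets. For neutral quadratic polynomials of high type, Avila and Cheraghi \cite{AC} proved by renormalization that the postcritical set is uniquely ergodic, which is stronger than Corollary \ref{cor:fatou}(2) for those maps. See \cite{Lim,DLZ} for recent work on neutral polynomials beyond high type. Hyperbolicity of all H\"older potentials was known under hypotheses of non-uniform expansion \cite{IR,LR}, and the parabolic theory is developed further in \cite{Ari}.

We borrow three ideas. The submodularity inequality is due to Solynin \cite{Sol}; see also Kraus and Roth \cite{KR}. Comparing hyperbolic metrics on complements of finite sets, before and after the critical values are added, is the starting point of a recent method of Ye, which is applied in \cite{Pet}. That method compares areas, whereas we need pointwise estimates. Finally, the record times of \S\ref{s:records} are those of Pliss \cite{Pliss}, and they play the role of the good orbit segments of \cite{HT}.

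In \S\ref{s:back} we collect background and prove the inequality for the hyperbolic metric. Theorem \ref{thm:C} is proved in \S\ref{s:main}. We deduce Theorem \ref{thm:B} and Corollaries \ref{cor:fatou} and \ref{cor:leb} in \S\ref{s:zero}, and Theorem \ref{thm:A} and Corollary \ref{cor:thermo} in \S\ref{s:crit}.

\section{Background}\label{s:back}

\subsection{Thermodynamic formalism}
All measures are Borel probability measures. The pressure of a continuous potential $\varphi:J\to\bbR$ is
\[
P(\varphi)=\sup_\mu\Big\{h_\mu(f)+\int\varphi\,d\mu\Big\},
\]
where $\mu$ ranges over the invariant measures on $J$. A measure that attains the supremum is an \emph{equilibrium state}. We use the following known results. They are not needed for Theorem \ref{thm:C}.

\begin{thm}[Przytycki \cite{P93}; Ruelle's inequality, see \cite{PU}]\label{thm:nonneg}
Every invariant measure $\mu$ on $J$ satisfies $\chi(\mu)\ge0$ and $h_\mu(f)\le2\chi(\mu)$.
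\end{thm}

\begin{thm}[Inoquio-Renteria and Rivera-Letelier \cite{IR}]\label{thm:IR}
A H\"older potential on $J$ is hyperbolic if and only if each of its equilibrium states has positive Lyapunov exponent.
\end{thm}

\begin{thm}[\cite{DU,P90,DPU,IR,SUZ}]\label{thm:classical}
A hyperbolic H\"older potential on $J$ has a unique equilibrium state. This measure is fully supported on $J$, has positive entropy, and has exponential decay of correlations for H\"older observables.
\end{thm}

\subsection{Dynamics of rational maps}
We refer to \cite{Milnor} for the facts in this paragraph. The map $f$ has at most $2d-2$ critical points and infinitely many repelling cycles. The iterated preimages of any point of $J$ are dense in $J$. Each parabolic cycle attracts a critical point. By Sullivan's theorem and the classification of periodic Fatou components, the orbit of each point of $\Crit\setminus\Crit_*$ stays at positive distance from $J$.

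Let $V:=f(\Crit)$ be the set of critical values, and let $V_*:=f(\Crit_*)$. For a continuous function $\varphi$ on $\RS$, we write $A(f,\varphi)$ for $A(f,\varphi|_J)$. The facts above give
\begin{equation}\label{Aformula}
A(f,\varphi)=\max_{v\in V_*}\ \limsup_{n\to\infty}\frac1nS_n\varphi(v)=\max_{\nu\in\cC}\int\varphi\,d\nu .
\end{equation}

\begin{lemma}\label{lem:convex}
Let $\mu$ be an invariant measure with $\int\varphi\,d\mu\le A(f,\varphi)$ for every continuous $\varphi:\RS\to\bbR$. Then $\mu\in\co\cC$. If $\mu$ is also ergodic, then $\mu\in\cC$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{Aformula} and the Hahn--Banach theorem. An ergodic measure is an extreme point of the set of invariant measures, and hence of $\co\cC$. By Milman's converse to the Krein--Milman theorem \cite[\S1]{Phelps}, the extreme points of the closed convex hull of the compact set $\cC$ belong to $\cC$.
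\end{proof}

\subsection{The hyperbolic metric}
Let $Z\subset\RS$ be a finite set with at least three points. We write $\lambda_Z$ for the density of the hyperbolic metric of $\RS\setminus Z$, of curvature $-1$, with respect to the spherical metric of curvature $1$. It has the following standard properties.
\begin{enumerate}
\item[(H1)] If $Z\subset Z'$, then $\lambda_Z\le\lambda_{Z'}$ on $\RS\setminus Z'$.
\item[(H2)] If $V\subset Z$, then $\lambda_{f^{-1}Z}(x)=\lambda_Z(fx)\,|f'(x)|$ for $x\notin f^{-1}Z$.
\item[(H3)] If $p\in Z$ and $s=\dist(x,p)$, then $\lambda_Z(x)\,s\log(1/s)\to1$ as $x\to p$.
\item[(H4)] We have $\Delta\log\lambda_Z=\lambda_Z^2+1$, where $\Delta$ is the spherical Laplacian.
\item[(H5)] If $\pi:\bbD\to\RS\setminus Z$ is a universal covering with $\pi(0)=x$, then $\lambda_Z(x)=2/|\pi'(0)|$. Here $\bbD$ carries the Euclidean metric.
\end{enumerate}

For a finite set $Y$ and a point $x\notin Z\cup Y$, the effect at $x$ of adding the punctures $Y$ is
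\[
I_Z(Y;x):=\log\frac{\lambda_{Z\cup Y}(x)}{\lambda_Z(x)}\ \geq 0 .
\]
Directly from the definition, we have the chain rule
\begin{equation}\label{chain}
I_Z(Y\cup Y';x)=I_Z(Y;x)+I_{Z\cup Y}(Y';x).
\end{equation}
The next lemma says that this effect is smaller when more punctures are already present. It is the case of finite sets in the inequality of \cite{Sol,KR}, and we include the short proof.

\begin{lemma}[Submodularity]\label{lem:submod}
If $Z\subset Z'$ and $x\notin Z'\cup Y$, then $I_{Z'}(Y;x)\le I_Z(Y;x)$.
\end{lemma}

\begin{proof}
Write $\lambda_0=\lambda_Z$, $\lambda_1=\lambda_{Z'}$, $\lambda_2=\lambda_{Z\cup Y}$ and $\lambda_3=\lambda_{Z'\cup Y}$. We must show that
\[
u:=\log\frac{\lambda_0\lambda_3}{\lambda_1\lambda_2}\le0 .
\]
By (H1), $u\le\log(\lambda_3/\lambda_1)$ and $u\le\log(\lambda_3/\lambda_2)$. By (H3), the first bound tends to $0$ at each point of $Z'$, and the second tends to $0$ at each point of $Y$. So if $u$ is positive somewhere, it attains a positive maximum on $\RS\setminus(Z'\cup Y)$. At that point $\lambda_3>\lambda_1\lambda_2/\lambda_0$, and (H4) gives
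\[
\Delta u=\lambda_0^2+\lambda_3^2-\lambda_1^2-\lambda_2^2>\frac{(\lambda_1^2-\lambda_0^2)(\lambda_2^2-\lambda_0^2)}{\lambda_0^2}\geq0 .
\]
This is impossible at a maximum.
\end{proof}

\begin{lemma}\label{lem:exposure}
Fix $Z$ and $\eta>0$. There is a constant $C$ such that $I_Z(Y;x)\le C$ for every $x\notin Z$ and every finite set $Y$ disjoint from $B(x,\eta)$.
\end{lemma}

\begin{proof}
Choose a small $\rho\in(0,\eta/2)$ so that the balls $B(p,\rho)$, $p\in Z$, are disjoint. Suppose first that $\dist(x,Z)\geq\rho/2$. Then $B(x,\rho/2)$ misses $Z\cup Y$, so the Schwarz lemma bounds $\lambda_{Z\cup Y}(x)$ from above in terms of $\rho$. Also, $\lambda_Z$ has a positive lower bound on $\RS\setminus Z$.

Suppose now that $\dist(x,p)<\rho/2$ for some $p\in Z$. Then the punctured ball $B(p,\rho)\setminus\{p\}$ misses $Z\cup Y$, so $\lambda_{Z\cup Y}(x)$ is at most its hyperbolic density at $x$. On $B(p,\rho/2)$, this density is at most a constant times $\lambda_Z$, by (H3).
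\end{proof}

\section{Proof of main result}\label{s:main}

Fix two distinct repelling cycles $Q_1$ and $Q_2$, each with at least three points. In this section $Q$ denotes either one, and all constants are chosen to work for both. We write $C(\eta)$ for the constant of Lemma \ref{lem:exposure} with $Z=Q$.

\subsection{Pulling back the hyperbolic metric}
Define finite sets by
\[
Z_0:=Q,\qquad Z_{t+1}:=f^{-1}(Z_t\cup V).
\]
Thus $Z_t=f^{-t}Q\cup f^{-1}V\cup\dots\cup f^{-t}V$. Since $f(Q)=Q$, these sets increase with $t$. For $v\in V$, $t\geq0$ and $y\notin Z_t\cup V$, define the \emph{weight}
\[
w_t^v(y):=I_{Z_t}(\{v\};y).
\]
We call an orbit segment $x_0,\dots,x_n$, where $x_k=f^kx_0$, \emph{regular} if none of $x_1,\dots,x_n$ lies in $V\cup Q_1\cup Q_2$. For a regular segment and $1\le j\le j+t\le n$, we have $x_j\notin Z_t\cup V$, so $w^v_t(x_j)$ is defined. The \emph{loss} at a time $1\le m\le n$ is
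\[
L(m):=\sum_{v\in V}\sum_{t=0}^{m-1}w^v_t(x_{m-t}).
\]

\begin{lemma}\label{lem:weights}
\leavevmode
\begin{enumerate}
\item If $i\le t$ and $y\notin Z_t\cup V$, then $w^v_t(y)\le w^v_i(y)$.
\item For a regular segment and $0\le k<m\le n$,
\[
\lambda_{Z_{m-k}}(x_k)\le e^{L(m)}\,\lambda_Q(x_m)\,|(f^{m-k})'(x_k)| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma \ref{lem:submod} for $Z_i\subset Z_t$. Adding the points of $V$ one at a time, \eqref{chain} and Lemma \ref{lem:submod} give $I_{Z_t}(V;y)\le\sum_{v}w^v_t(y)$. By (H2), for $0\le t<m$,
\begin{align*}
\lambda_{Z_{t+1}}(x_{m-t-1})&=\lambda_{Z_t\cup V}(x_{m-t})\,|f'(x_{m-t-1})|\\
&\le\lambda_{Z_t}(x_{m-t})\exp\Big(\sum_vw^v_t(x_{m-t})\Big)\,|f'(x_{m-t-1})| .
\end{align*}
Multiplying over $0\le t<m-k$ proves (2).
\end{proof}

The loss can be arbitrarily large. We now show that all but a bounded part of it comes from critical orbits that arrive close to $x_m$.

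\begin{lemma}\label{lem:far}
For a regular segment, a time $1\le m\le n$, a critical value $v$ and $\eta>0$,
\[
\sum_{\substack{0\le t<m\\ \dist(f^tv,\,x_m)\geq\eta}}w^v_t(x_{m-t})\le C(\eta).
\]
\end{lemma}

\begin{proof}
Let $F$ be the set of points $f^tv$ with $0\le t<m$ and $\dist(f^tv,x_m)\geq\eta$. Put $F_t=f^{-t}F$. Since $x_m\notin F$, we have $x_{m-t}\notin F_t$, and we can define
\[
E_t:=I_{Z_t}(F_t;x_{m-t})\geq0\qquad(0\le t\le m).
\]
Fix $t<m$. We have $Z_{t+1}=f^{-1}(Z_t\cup V)$ and $Z_{t+1}\cup F_{t+1}=f^{-1}(Z_t\cup V\cup F_t)$. Apply (H2) to both sets. The factor $|f'(x_{m-t-1})|$ is nonzero and cancels, so
\[
E_{t+1}=I_{Z_t\cup V}(F_t;x_{m-t}).
\]
By Lemma \ref{lem:submod}, $E_{t+1}\le E_t$. If moreover $f^tv\in F$, then $v\in F_t$. In this case \eqref{chain} and Lemma \ref{lem:submod} give
\[
E_t=I_{Z_t}(\{v\};x_{m-t})+I_{Z_t\cup\{v\}}(F_t;x_{m-t})\geq w^v_t(x_{m-t})+E_{t+1}.
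\]
Summing over $t$, the sum in the statement is at most $E_0=I_Q(F;x_m)$. This is at most $C(\eta)$ by Lemma \ref{lem:exposure}.
\end{proof}

Two normal family arguments will turn a bound on the loss into expansion and into inverse branches.

\begin{lemma}\label{lem:normal}
Let $\Lambda>0$.
\begin{enumerate}
\item There are $T\geq1$ and an open neighborhood $U$ of $J$ such that $\lambda_{Z_T}\geq\Lambda$ on $U\setminus Z_T$.
\item There is $r>0$ such that, if $m\geq1$, $x\notin Z_m$ and $\lambda_{Z_m}(x)\le\Lambda|(f^m)'(x)|$, then $f^m$ has an inverse branch on $B(f^mx,r)$ that sends $f^mx$ to $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) fails. Then for each $T$ there is $y_T\notin Z_T$ with $\dist(y_T,J)<1/T$ and $\lambda_{Z_T}(y_T)<\Lambda$. Take universal coverings $\pi_T:\bbD\to\RS\setminus Z_T$ with $\pi_T(0)=y_T$. They omit $Q$, so by Montel's theorem a subsequence converges to a map $\pi$. We have $\pi(0)\in J$, and $|\pi'(0)|\geq2/\Lambda$ by (H5). So $\pi(\bbD)$ is an open set that meets $J$, and it contains a point $q\in f^{-s}Q$ for some $s$. By Hurwitz's theorem, $\pi_T$ takes the value $q$ for arbitrarily large $T$. This is impossible, because $q\in Z_T$ for $T\geq s$.

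For (2), take a universal covering $\pi:\bbD\to\RS\setminus Z_m$ with $\pi(0)=x$, and let $g=f^m\circ\pi$. Then $g$ omits $Q$, and $|g'(0)|\geq2/\Lambda$ by (H5). The maps $\bbD\to\RS$ with these two properties form a normal family, and each limit is univalent near $0$. Hence there is $r>0$ such that each of them has an inverse branch on $B(g(0),r)$ that sends $g(0)$ to $0$. The composition of $\pi$ with this branch is the required branch of $f^{-m}$.
\end{proof}

\subsection{Record times}\label{s:records}
Fix $\varphi$ and $a$ as in Theorem \ref{thm:C}. Choose $b$ and $\gamma>0$ with
\[
A(f,\varphi)<b-2\gamma<b<a,
\]
and set
\[
M:=\max|\varphi|+|b|+\gamma,\qquad\theta:=\frac{\gamma}{2M}\le\frac12,\qquad\sigma:=\frac{a-b}{M}.
\]
Choose $\eta>0$ so that $|\varphi(p)-\varphi(q)|\le\gamma$ whenever $\dist(p,q)<\eta$, and so that the orbits of the points of $V\setminus V_*$ stay at distance at least $2\eta$ from $J$. Let $U_0:=\{x:\dist(x,J)<\eta\}$. By \eqref{Aformula}, there is $t_0\geq1$ such that
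\begin{equation}\label{t0}
S_t\varphi(v)\le(b-2\gamma)t\qquad\text{for all }t\geq t_0\text{ and }v\in V_* .
\end{equation}

Until the last paragraph of this section, $x_0,\dots,x_n$ is a regular orbit segment in $U_0$ with $S_n\varphi(x_0)>an$. No constant will depend on the segment. We call $m\in\{1,\dots,n\}$ a \emph{record time} if
\[
S_t\varphi(x_{m-t})\geq bt\qquad\text{for all }1\le t\le m,
\]
and we write $\cR$ for the set of record times. The sequence $s_k=S_k\varphi(x_0)-bk$ has $s_0=0$, has increments at most $M$, and has $s_n>(a-b)n$. Its running maximum can increase only at record times. Therefore
\begin{equation}\label{pliss}
\#\cR\geq\sigma n .
\end{equation}
A long segment that ends at a record time must often be far from each critical orbit.

\begin{lemma}\label{lem:separate}
If $m\in\cR$, $t_0\le t\le m$ and $v\in V$, then $\dist(f^iv,x_{m-t+i})\geq\eta$ for at least $\theta t$ indices $0\le i<t$.
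\end{lemma}

\begin{proof}
If $v\notin V_*$, this holds for every index. Let $v\in V_*$, and let $k$ be the number of such indices. By \eqref{t0} and the definition of a record time,
\[
2\gamma t\le S_t\varphi(x_{m-t})-S_t\varphi(v)\le\gamma t+2Mk .\qedhere
\]
\end{proof}

We deal with times $t<t_0$ by keeping away from the finite set
\[
V':=\{f^tv:v\in V,\ 0\le t<t_0\}.
\]

\begin{lemma}\label{lem:avoid}
There are $\delta>0$ and $n_1$ such that, if $n\geq n_1$, then for a suitable choice of $Q\in\{Q_1,Q_2\}$ at least $3\sigma n/8$ record times $m$ satisfy $\dist(x_m,V'\cup Q)\geq\delta$.
\end{lemma}

\begin{proof}
Let $V'_*$ be the set of points of $V'$ that lie in the orbit of a point of $V_*$. By \eqref{Aformula}, there is $t_1\geq1$ such that $S_t\varphi(p)\le(b-2\gamma)t$ for all $t\geq t_1$ and $p\in V'_*$. Choose an integer $N\geq8t_1/\sigma$ and let $n_1=N$. Choose
\[
0<\delta<\min\{\eta,\ \tfrac12\dist(Q_1,Q_2)\}
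\]
so that $\dist(y,p)<\delta$ implies $\dist(f^iy,f^ip)<\eta$ for $0\le i<N$.

Suppose that $\dist(x_m,p)<\delta$ for some $p\in V'$. Since $x_m\in U_0$, we have $p\in V'_*$. So $S_t\varphi(x_m)\le(b-\gamma)t$ for $t_1\le t\le N$, and $m+t$ is not a record time for these $t$. It follows that each block of $N$ consecutive integers contains at most $t_1$ record times $m$ with $\dist(x_m,V')<\delta$. For $n\geq N$, the total number of such times is at most
\[
t_1(n/N+1)\le 2t_1n/N\le\sigma n/4 .
\]
By \eqref{pliss}, at least $3\sigma n/4$ record times remain. No point is within $\delta$ of both $Q_1$ and $Q_2$, so one of the two cycles is suitable for at least half of them.
\end{proof}

\subsection{Loss estimate}
Lemma \ref{lem:far} controls the critical orbits that are far away at the \emph{last} time of a segment. Lemma \ref{lem:separate} says only that they are far away at many \emph{intermediate} times. We connect the two by summing over all end times and using the monotonicity of the weights.

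\begin{prop}\label{prop:count}
For each $v\in V$,
\[
\sum_{m\in\cR}\ \sum_{t_0\le t<m}w^v_t(x_{m-t})\le\frac{6\,C(\eta)}{\theta^2}\,n .
\]
\end{prop}

\begin{proof}
For $j\geq1$, $i\geq0$ and $j+i\le n$, let $\varepsilon(j,i)=1$ if $\dist(f^iv,x_{j+i})\geq\eta$, and let $\varepsilon(j,i)=0$ otherwise. Define
\[
D_i:=\sum_{j=1}^{n-i}\varepsilon(j,i)\,w^v_i(x_j)\qquad(0\le i<n).
\]
Group the terms of $\sum_iD_i$ according to the value of $m=j+i$. Lemma \ref{lem:far} applies to each group, so
\begin{equation}\label{sumD}
\sum_{i=0}^{n-1}D_i\le C(\eta)\,n .
\end{equation}
For $t_0\le t<n$ and $0\le i<t$, let
\[
W_t:=\sum_{m\in\cR,\ m>t}w^v_t(x_{m-t}),\qquad
W_{t,i}:=\sum_{m\in\cR,\ m>t}\varepsilon(m-t,i)\,w^v_t(x_{m-t}).
\]
The left side of the proposition is $\sum_{t_0\le t<n}W_t$. We have three inequalities:
\[
W_{t,i}\le W_t,\qquad W_{t,i}\le D_i,\qquad\sum_{i=0}^{t-1}W_{t,i}\geq\theta t\,W_t .
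\]
The first is clear. The second follows from Lemma \ref{lem:weights}(1), because distinct $m$ give distinct $j=m-t$. The third is Lemma \ref{lem:separate}.

Suppose that $W_t>0$, and let $k$ be the number of indices $i<t$ with $W_{t,i}\geq\theta W_t/2$. The first and third inequalities give
\[
\theta tW_t\le kW_t+\theta tW_t/2,
\]
so $k\geq\theta t/2$. By the second inequality, at least $\lceil\theta t/2\rceil$ of the numbers $D_i$ are at least $\theta W_t/2$. Let $D_1^*\geq D_2^*\geq\dots\geq D^*_n$ be the numbers $D_0,\dots,D_{n-1}$ in decreasing order. We have shown that
\[
W_t\le\frac2\theta\,D^*_{\lceil\theta t/2\rceil},
\]
and this is trivially true when $W_t=0$. Each integer equals $\lceil\theta t/2\rceil$ for at most $2/\theta+1\le3/\theta$ values of $t$. Summing over $t$ and using \eqref{sumD} completes the proof.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:C}}
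Assume $n\geq n_1$, and choose $Q$ as in Lemma \ref{lem:avoid}. By Proposition \ref{prop:count} and Markov's inequality, all but at most $\sigma n/8$ record times $m$ satisfy
\begin{equation}\label{long}
\sum_{v\in V}\ \sum_{t_0\le t<m}w^v_t(x_{m-t})\le\frac{48\,\#V\,C(\eta)}{\sigma\theta^2}.
\end{equation}
Let $G$ be the set of record times that satisfy both \eqref{long} and $\dist(x_m,V'\cup Q)\geq\delta$. Then $\#G\geq\sigma n/4$.

Let $m\in G$. For $t<t_0$ we have $f^tv\in V'$, so $\dist(f^tv,x_m)\geq\delta$. By Lemma \ref{lem:far}, the terms of $L(m)$ with $t<t_0$ add up to at most $\#V\,C(\delta)$. Together with \eqref{long}, this bounds $L(m)$. The density $\lambda_Q(x_m)$ is also bounded, since $\dist(x_m,Q)\geq\delta$. By Lemma \ref{lem:weights}(2), there is a constant $K$, independent of the segment, such that
\begin{equation}\label{key}
\lambda_{Z_{m-k}}(x_k)\le K\,|(f^{m-k})'(x_k)|\qquad\text{for all }m\in G\text{ and }0\le k<m .
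\end{equation}
Taking $k=0$, conclusion (1) of the theorem follows from Lemma \ref{lem:normal}(2) with $\Lambda=K$.

Now take $T$ and $U\subset U_0$ from Lemma \ref{lem:normal}(1) with $\Lambda=eK$. Set
\[
\kappa:=\frac{\sigma}{8T},\qquad n_0:=\max\{n_1,\lceil 8T/\sigma\rceil\},
\]
and suppose that $n\geq n_0$ and that the segment lies in $U$. By \eqref{key} and (H1),
\[
|(f^{m-k})'(x_k)|\geq e\qquad\text{whenever }m\in G\text{ and }0\le k\le m-T .
\]
List $G$ as $m_1<\dots<m_\ell$. Then $\ell\geq\sigma n/4\geq2T$, so $p:=\lfloor\ell/T\rfloor\geq\ell/(2T)\geq\kappa n$. The times
\[
0<m_{\ell-(p-1)T}<\dots<m_{\ell-T}<m_\ell
\]
cut $[0,m_\ell]$ into $p$ intervals, each of length at least $T$ and each ending in $G$. Hence $|(f^{m_\ell})'(x_0)|\geq e^p\geq e^{\kappa n}$. This is conclusion (2).

It remains to remove the assumption that the segment is regular. For fixed $n$, the hypotheses of the theorem define an open set of points $x$, and only finitely many of these have a segment that is not regular. Approximate such a point by points with regular segments, and pass to a subsequence along which $G$ is constant. Conclusion (2) passes to the limit. So does conclusion (1), because the inverse branches of the fixed rational map $f^m$ on a ball form a normal family. \qed

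\section{Measures with zero exponent}\label{s:zero}

We first restate Theorem \ref{thm:C} for measures.

\begin{prop}\label{prop:measures}
Let $\varphi$, $a$, $U$ and $\kappa$ be as in Theorem \ref{thm:C}. If $\mu$ is an ergodic measure with $\mu(U)=1$ and $\int\varphi\,d\mu>a$, then $\chi(\mu)\geq\kappa$.
\end{prop}

\begin{proof}
The function $\log|f'|$ is bounded above, so the ergodic theorem applies to it. For $\mu$-almost every $x$, the orbit of $x$ stays in $U$, we have $S_n\varphi(x)>an$ for all large $n$, and $\frac1m\log|(f^m)'(x)|\to\chi(\mu)$. For each large $n$, Theorem \ref{thm:C} gives $m\in[\kappa n,n]$ with $\log|(f^m)'(x)|\geq\kappa n\geq\kappa m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\chi(\mu_k)\to0$, and let $\mu$ be an accumulation point of $(\mu_k)$. Fix a continuous $\varphi$ and $a>A(f,\varphi)$. By Theorem \ref{thm:nonneg}, the ergodic components of $\mu_k$ have nonnegative exponent. By Proposition \ref{prop:measures}, those on which $\varphi$ has integral greater than $a$ have exponent at least $\kappa$. Their total mass is therefore at most $\chi(\mu_k)/\kappa$, which tends to $0$. Hence $\int\varphi\,d\mu\le a$. Since $a$ and $\varphi$ were arbitrary, Lemma \ref{lem:convex} gives (2). Applying the same argument to a constant sequence, the second claim of Lemma \ref{lem:convex} gives (1).
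\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fatou}]
For (1), let $\varphi=-\dist(\cdot,K)$. If there is no such critical point, then $A(f,\varphi)<0$ by \eqref{Aformula}. Choose $a<0$ with $a>A(f,\varphi)$, and apply Theorem \ref{thm:C} with $n=n_0$. Since $\varphi$ vanishes on $K$, each $x\in K$ has a time $1\le m\le n_0$ with $|(f^m)'(x)|\geq e^{\kappa n_0}$. Iterating, the derivative along each orbit in $K$ grows at rate at least $\kappa$ along a sequence of times with gaps at most $n_0$. As $|f'|$ is bounded above, $K$ is expanding. This is a contradiction.

For (2), the measure on a Cremer cycle is ergodic, lies on $J$ and has zero exponent, so it belongs to $\cC$ by Theorem \ref{thm:B}.

Now consider a rotation domain of period $p$. Let $\psi$ be a conformal map onto it, defined on a round disk or annulus, that conjugates an irrational rotation to $f^p$. We normalize so that the chosen side corresponds to $|\zeta|=1$. For $s$ near $1$, push forward normalized arc length on $|\zeta|=s$ by each of $\psi,f\circ\psi,\dots,f^{p-1}\circ\psi$, and let $\mu_s$ be the average of these $p$ measures. Then $\mu_s$ is ergodic and $\chi(\mu_s)=0$.

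The image of $\psi$ has finite spherical area, so $\psi$ has radial limits almost everywhere. Thus, as $s\to1$, the measures $\mu_s$ converge to the harmonic measure $\mu$. It is ergodic, because it is a factor of the height $p$ tower over an irrational rotation. Given $\varphi$ and $a>A(f,\varphi)$, we have $\mu_s(U)=1$ for $s$ close to $1$, so $\int\varphi\,d\mu_s\le a$ by Proposition \ref{prop:measures}. Hence $\int\varphi\,d\mu\le A(f,\varphi)$, and $\mu\in\cC$ by Lemma \ref{lem:convex}.

Harmonic measure has no atoms. So in both cases $\mu$ is not carried by a parabolic cycle, and the critical point in question lies in $J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:leb}]
Suppose that $x\in J$ and that $(e_n(x))$ has an accumulation point outside $\co\cC$. By Lemma \ref{lem:convex}, there are $\varphi$ and $a>A(f,\varphi)$ with $S_n\varphi(x)>an$ for infinitely many $n$. Theorem \ref{thm:C} gives times $m_i\to\infty$ with $|(f^{m_i})'(x)|\to\infty$, and inverse branches on $B(f^{m_i}x,r)$ that send $f^{m_i}x$ to $x$. After decreasing $r$, each of these balls misses $Q_1$ or $Q_2$. Each branch then omits one of these cycles, so the Koebe distortion theorem applies with uniform constants.

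Since $J\neq\RS$, the set $J$ is nowhere dense. By compactness, each ball of radius $r/2$ centered in $J$ contains a ball of a fixed radius in the Fatou set. Pulling these balls back shows that $x$ is not a Lebesgue density point of $J$.
\end{proof}

\section{The hyperbolicity criterion}\label{s:crit}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $A(f,\varphi)<P(\varphi)$, and let $\mu$ be an equilibrium state. If $\chi(\mu)$ is not positive, then $\chi(\mu)=h_\mu(f)=0$ by Theorem \ref{thm:nonneg}. Theorem \ref{thm:B}(2), applied to the constant sequence, gives $\mu\in\co\cC$. By \eqref{Aformula},
\[
P(\varphi)=\int\varphi\,d\mu\le A(f,\varphi),
\]
a contradiction. So every equilibrium state has positive exponent, and $\varphi$ is hyperbolic by Theorem \ref{thm:IR}. The stated properties of its equilibrium state follow from Theorem \ref{thm:classical}.

Suppose now that the gap fails. By \eqref{Aformula}, there is $\nu\in\cC$ with $\int\varphi\,d\nu\geq P(\varphi)$. By the definition of pressure, equality holds and $h_\nu(f)=0$. So $\nu$ is an equilibrium state with zero entropy. For every $n$ we have $\sup_J\frac1nS_n\varphi\geq\int\varphi\,d\nu=P(\varphi)$, so $\varphi$ is not hyperbolic.
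\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:thermo}]
Under the hypothesis of (1), Theorem \ref{thm:B}(1) shows that no ergodic measure on $J$ has zero exponent. By Theorem \ref{thm:nonneg} and the ergodic decomposition, every invariant measure on $J$ has positive exponent, and Theorem \ref{thm:IR} applies.

Under the hypothesis of (2), each point of $\Crit_*$ contributes one measure to $\cC$. So $\#\cC\le2d-2$, and Theorem \ref{thm:B}(1) applies.

In (3), one direction is Theorem \ref{thm:classical}. Conversely, if $\varphi$ is not hyperbolic, the proof of Theorem \ref{thm:A} gives an equilibrium state in $\cC$. By hypothesis, this measure is not fully supported.
\end{proof}

\begin{remark}
We leave three questions open. We do not decide whether the equivalence in Corollary \ref{cor:thermo}(3) persists when $\cC$ contains a fully supported measure. We do not decide whether, in Corollary \ref{cor:fatou}(2), the whole sequence $(e_n(c))$ converges for some critical point $c$. Finally, the uniqueness theorem of \cite{HT} for parabolic maps also covers some potentials that are not H\"older. Theorem \ref{thm:C} holds for all continuous potentials, but we have deduced uniqueness only in the H\"older class.
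\end{remark}

\end{document}
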